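\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\ep}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Singular solutions of quasilinear equations]
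{Classification of singular solutions\\ to quasilinear equations of\\ Lane--Emden type with absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All nonnegative solutions of
$$-\Delta_p u+u^q=0\quad\text{in }\RR^n\setminus K$$
are classified, where $1<p<n$, $q>p-1$, and $K$ is an arbitrary compact set of zero $p$-capacity. Every solution is $\sigma$-moderate: it is an increasing limit of solutions with finite measure data on $K$. Solutions are in order-preserving one-to-one correspondence with fine traces. These are possibly infinite measures on $K$, two of which are identified if they agree on the sets that are quasi-open for the Bessel capacity of order $p$ and exponent $\frac{q}{q-p+1}$. Operators with measurable coefficients are allowed.

The proof uses Wolff's potentials, a dyadic extremal problem, and test functions that depend on the ratio of two solutions. It does not rely on Green's functions, subadditivity, or probability.
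\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the singularities of nonnegative solutions to the model equation
\begin{equation}\label{model}
-\Delta_p u+u^q=0\quad\text{in }\RR^n\setminus K,
\end{equation}
and to its analogues with measurable coefficients. Here $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$, $1<p<n$, $q>p-1$, and $K$ is a compact set of zero $p$-capacity. Such a set is invisible to bounded solutions. The problem is to describe the unbounded ones.

For the equation with a source term, $-\Delta_pu=u^q+\mu$, Phuc and Verbitsky \cite{PV} characterized the admissible data and the removable sets by means of the Bessel capacity of order $p$ and exponent $\frac q{q-p+1}$. In that case a nonnegative solution off $K$ is $p$-superharmonic, so it always leaves a finite measure on $K$. For \eqref{model} this is false. The absorption term can balance an infinite mass, and the portions of $K$ that carry finite and infinite mass may both be dense in $K$.

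When $K$ is a point, the answer is classical. The singularity is removable if $q\ge \frac{n(p-1)}{n-p}$ \cite{VV}, and otherwise it is described by a mass $c\in[0,\infty]$ \cite{FV}. For larger sets and $p\ne2$, the published results that we know of treat existence and removability. Bidaut-V\'eron \cite{BV} found necessary conditions on measure data. Bidaut-V\'eron, Nguyen and V\'eron \cite{BNV} solved $-\Delta_pu+u^q=\mu$ for finite measures that are absolutely continuous with respect to the above capacity. Nguyen and V\'eron \cite{NV} gave sufficient conditions for blow-up at the boundary.

For $p=2$, the finite admissible measures and the removable sets were determined by Baras and Pierre \cite{BP}. The classification of \emph{all} solutions was carried out for singularities on the boundary of a smooth domain. Dynkin and Kuznetsov \cite{DK} introduced the fine trace and showed that it classifies the $\sigma$-moderate solutions, that is, the increasing limits of solutions with finite measure data; see also \cite{MV1}. The remaining and hardest step was to prove that every solution is $\sigma$-moderate. This was done by Mselati \cite{Ms} for $q=2$, Dynkin \cite{D} for $q\le2$, and Marcus \cite{Ma} for all supercritical $q$. For interior singular sets, Marcus and V\'eron \cite{MV2} proved that the maximal solution is $\sigma$-moderate. Saintier and V\'eron \cite{SV} conjectured the same for arbitrary solutions, in a semilinear setting with a measure as coefficient. The arguments for $p=2$ use integral representations and the fact that a sum of solutions is a supersolution. Neither is available for $p\neq2$.

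In this paper we obtain the complete classification for \eqref{model}. We prove that every solution is $\sigma$-moderate, and that the solutions correspond bijectively to the fine traces on $K$. There is no restriction on $q>p-1$ or on the geometry of $K$.

The main step is a thinning theorem for the data (Theorem \ref{thin}). Suppose that $U$ is a bounded solution of $-\Delta_pU+U^q=\mu$, and that $\mu$ is supported in a given ball. We show that almost all of $\mu$ can be discarded. More precisely, there is a measure $\sigma\le\mu$ whose solution reproduces $U$ to a prescribed accuracy away from the support, and whose mass is bounded \emph{independently of $\mu$ and of $\sup U$}. The measure $\sigma$ is selected by iterating a dyadic extremal problem. Each iteration multiplies the mass by at most a fixed constant, and divides the error by a constant that can be made as large as we please.

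Several ideas are borrowed. The dyadic model and the potential estimates come from \cite{HW}, \cite{KM}, and \cite{PV}. Capacitary cutoff functions go back to \cite{BP}. Our extremal problem is a discrete relative of the $\mu$-capacity of Dal Maso and Mosco \cite{DM}. Test functions that depend on a ratio of solutions appear in \cite{DS} and \cite{BC}. The smoothing in Sec.~\ref{moderate} is in the spirit of the Lipschitz truncation used for $p=n$ in \cite{DHM}.

Our results concern interior singularities only. We do not treat singularities on the boundary of a domain, nor the Hessian operators of \cite{PV}. We also require the usual quantitative form of monotonicity, which is stronger than the assumption made in \cite{PV}.

\section{Main results}

Let $1<p<n$ and $q>p-1$. Let $\A(x,\xi)$ be measurable in $x$, with $\A(x,t\xi)=t|t|^{p-2}\A(x,\xi)$ for $t\neq0$. Suppose that, for some $\alpha,\beta>0$,
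\begin{align}
(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')&\ge\alpha(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\label{A1}\\
|\A(x,\xi)-\A(x,\xi')|&\le\beta(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.\label{A2}
\end{align}
We omit $x$ from the notation and write $Lu=-\operatorname{div}\A(\nabla u)$. The principal example is $L=-\Delta_p$. Set
$$\kappa=q-p+1,\qquad s=\frac q\kappa,\qquad s'=\frac s{s-1}=\frac q{p-1}.$$
With $\G_p$ denoting the Bessel potential of order $p$, let
$$\Cp(E)=\inf\{\|f\|_{L^s}^s:\ f\ge0,\ \G_pf\ge1\text{ on }E\}.$$
Unless stated otherwise, the constants $C$, $c$ depend only on $n,p,q,\alpha,\beta$. All measures are nonnegative.

Throughout, $K\subset\RR^n$ is a nonempty compact set of zero $p$-capacity. We denote by $\UU(K)$ the set of nonnegative continuous functions $u\in W^{1,p}_\loc(\RR^n\setminus K)$ such that
$$Lu+u^q=0\quad\text{in }\RR^n\setminus K.$$
We call $u\in\UU(K)$ \emph{moderate} if $u\in L^q_\loc(\RR^n)$. We call it \emph{$\sigma$-moderate} if it is the limit of a nondecreasing sequence of moderate solutions.

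\begin{theorem}\label{T1}
Every $u\in\UU(K)$ is $\sigma$-moderate.
\end{theorem}

To turn this into a classification, we need a description of the moderate solutions. Let $\MM(K)$ be the class of finite measures on $K$ that vanish on Borel sets of zero capacity $\Cp$.

\begin{theorem}\label{T2}
If $u\in\UU(K)$ is moderate, then $|\nabla u|^{p-1}\in L^1_\loc(\RR^n)$, and $Lu+u^q=\mu$ in $\DD'(\RR^n)$ for some $\mu\in\MM(K)$. Each $\mu\in\MM(K)$ arises in this way from exactly one moderate solution $u_\mu$. Moreover, $u_\mu\le u_\nu$ if and only if $\mu\le\nu$.
\end{theorem}

For the $p$-Laplacian in bounded domains, the existence assertion is due to \cite{BNV}. The comparison assertion does not follow from the uniqueness results of \cite{DMOP}, since $\mu$ is singular with respect to the $p$-capacity. We give a full proof.

Let $\NN(K)$ be the class of Borel measures $\nu$ on $K$, not necessarily $\sigma$-finite, that are limits of nondecreasing sequences $\nu_j\in\MM(K)$. A Borel set $O\subset\RR^n$ is \emph{quasi-open} if for every $\ep>0$ there is an open set $G$ with $\Cp(G)<\ep$ such that $O\cup G$ is open. A \emph{fine trace} on $K$ is a class of measures in $\NN(K)$ that agree on all quasi-open sets. The next theorem is our main result.

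\begin{theorem}\label{T3}
For $\nu\in\NN(K)$, the limit $u_\nu=\lim_j u_{\nu_j}$ belongs to $\UU(K)$ and does not depend on the sequence $\{\nu_j\}$. Every $u\in\UU(K)$ is of this form. For $\nu,\nu'\in\NN(K)$, the following statements are equivalent.\\
{\rm(i)} $u_\nu\le u_{\nu'}$ in $\RR^n\setminus K$.\\
{\rm(ii)} $\nu(O)\le\nu'(O)$ for every quasi-open set $O$.\\
Thus $\UU(K)$ is in one-to-one correspondence with the fine traces on $K$. The trace of $u=u_\nu$ is recovered from the formula
\begin{equation}\label{recover}
\nu(O)=\sup\{\mu(O):\ \mu\in\MM(K),\ u_\mu\le u\},\qquad O\text{ quasi-open}.
\end{equation}
\end{theorem}

\begin{corollary}\label{C1}
Up to a canonical order isomorphism, $\UU(K)$ does not depend on $\A$. It has a largest element. The rule $u_\nu\oplus u_{\nu'}=u_{\nu+\nu'}$ defines a commutative, associative, and order-preserving addition on $\UU(K)$.
\end{corollary}

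\begin{corollary}\label{C2}
If $q<\frac{n(p-1)}{n-p}$, then $\UU(K)$ is in one-to-one correspondence with the pairs $(\Sigma,\mu)$, where $\Sigma\subset K$ is closed and $\mu$ is a Radon measure on $K\setminus\Sigma$.
\end{corollary}

For $K=\{0\}$, Corollary \ref{C2} gives the family of solutions indexed by $c\in[0,\infty]$ that is known from \cite{FV} when $L=-\Delta_p$.

\section{A discrete model}

For a measure $\mu$ on $\RR^n$, we use the truncated Wolff and Riesz potentials
$$\W^r\mu(x)=\int_0^r\Big[\frac{\mu(B_t(x))}{t^{n-p}}\Big]^{\frac1{p-1}}\frac{dt}t,\qquad
\I^r\mu(x)=\int_0^r\frac{\mu(B_t(x))}{t^{n-p}}\frac{dt}t,$$
and write $\W=\W^\infty$. The letter $Q$ denotes a dyadic cube of side $\ell=\ell(Q)\le1$, and $aQ$ is the open concentric cube of side $a\ell$. For $0<r\le1$ let
$$\EE_r(\mu)=\sum_{\ell(Q)\le r}\mu(2Q)^{s'}\ell^{(ps-n)(s'-1)}.$$
Wolff's inequality, in the form given by \cite[Proposition 5.1]{PV} and its proof, states that for each fixed $a>0$,
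\begin{equation}\label{wolff}
\EE_r(\mu)\asymp\int(\W^{ar}\mu)^q\,dx\asymp\int(\I^{ar}\mu)^{s'}dx.
\end{equation}
Also $\EE_1(\mu)\asymp\|\G_p\mu\|_{L^{s'}}^{s'}$; see \cite{HW} and \cite[Secs. 3.6, 4.5]{AH}. We say that $\mu$ has \emph{finite energy} if $\EE_1(\mu)<\infty$. Every $\mu\in\MM(K)$ is the limit of a nondecreasing sequence of measures of finite energy (see \cite{FP}, \cite{BP}).

For a sequence $c=\{c_Q\}$ of nonnegative numbers, put
$$\|c\|^s=\sum_Qc_Q^s\ell^{n-ps},\qquad Pc=\sum_Qc_Q\chi_{2Q},\qquad \lambda_Q=(c_Q\ell^{-p})^{1/\kappa}.$$
By H\"older's inequality,
\begin{equation}\label{pair}
\sum_Qc_Q\,\mu(3Q)\le C\|c\|\,\EE_1(\mu)^{1/s'}.
\end{equation}
By Wolff's inequality and the dual description of capacities \cite[Sec. 2.5]{AH}, for Borel sets $E$,
\begin{equation}\label{cap}
\Cp(E)\asymp\inf\{\|c\|^s:\ Pc\ge1\text{ on }E\}.
\end{equation}

We convert sequences into test functions by grouping the cubes according to the size of $\lambda_Q$.

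\begin{definition}{\rm
A \emph{cutoff system} is a countable family of pairs $(\zeta_i,\lambda_i)$. Here $\lambda_i\in2^{\ZZ}$, each value occurs at most twice, and $\zeta_i\ge0$ is a Lipschitz function with $|\nabla\zeta_i|^p\le\lambda_i^\kappa$. We set
$$\Phi=\sum_i\zeta_i^p,\qquad\eta=(1-\Phi)_+,\qquad\rho=\sum_i\zeta_i^{p-1}|\nabla\zeta_i|,$$
and $w(x)=\sup\{\lambda_i:\zeta_i(x)>0\}$, with $\sup\emptyset=0$. The system is \emph{bounded} if $\sup_i\lambda_i<\infty$.}
\end{definition}

Summing a geometric series and using H\"older's inequality, we get
\begin{equation}\label{geom}
\sum_{i:\,\zeta_i>0}\lambda_i^a\le C(a)\,w^a\quad(a>0),\qquad \rho^p\le Cw^\kappa\ \text{ a.e. on }\{\eta>0\}.
\end{equation}
For a bounded system, $\eta$ is Lipschitz and $|\nabla\eta|\le p\rho$.

\begin{lemma}\label{system}
If $\|c\|<\infty$, there is a cutoff system, in which each value $\lambda_i$ occurs once, such that
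$$8\sum_Qc_Q\chi_{\frac52Q}\le\Phi\le C\sum_Qc_Q\chi_{3Q},\qquad w\le C\sup_Q\lambda_Q\chi_{3Q}.$$
In particular $\int w^q\,dx\le C\|c\|^s$. The system is bounded if $\sup_Q\lambda_Q<\infty$.
\end{lemma}

\begin{proof}
Take $\psi_Q$ with $\chi_{\frac52Q}\le\psi_Q\le\chi_{3Q}$ and $|\nabla\psi_Q|\le4/\ell$. For each $i\in\ZZ$ for which the following set is nonempty, let
$$\zeta_i=A\sup\{c_Q^{1/p}\psi_Q:\ c_Q>0,\ 2^{i-1}<\lambda_Q\le2^i\}.$$
Then $|\nabla\zeta_i|\le4A\,2^{i\kappa/p}$, so we may take $\lambda_i=2^{i+i_0}$ with a fixed $i_0$. In the $i$-th group, $c_Q\asymp2^{i\kappa}\ell^p$, and each point lies in a bounded number of cubes $3Q$ of each size. Hence the sum of $c_Q\chi_{\frac52Q}$ over the group is at most a constant times its largest term. This gives the lower bound for $\Phi$ if $A$ is a large constant. The other bounds are clear, since $\lambda_Q^q|3Q|=3^nc_Q^s\ell^{n-ps}$.
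\end{proof}

To any such system we may add one pair with $\zeta=\dist(\cdot,F)/r$ and $\lambda\asymp r^{-p/\kappa}$. This confines $\eta$ to the $r$-neighborhood of $F$.

Now let $\mu$ be a finite measure such that $\mu(B_r)\le C_\mu r^{n-p}$ for all balls. Then $\EE_1(\mu)<\infty$, because the term of $\EE_1(\mu)$ indexed by $Q$ is at most a constant times $\ell^p\mu(2Q)$. For a nonempty closed set $H$, let $\QQ(H)=\{Q:3Q\cap H=\emptyset\}$, and define
\begin{equation}\label{extremal}
\CC_\mu(H)=\inf_c\Big\{\frac1s\|c\|^s+\frac12\int(1-Pc)_+^2\,d\mu\Big\},
\end{equation}
where $c$ runs over the nonnegative sequences supported on $\QQ(H)$.

\begin{proposition}\label{equil}
The infimum in \eqref{extremal} is attained at some $c$. Let $d\mu'=(1-Pc)_+d\mu$, and consider the cutoff system associated with $c$ by Lemma \ref{system}. Then the following hold, with constants independent of $\mu$ and $H$.\\
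{\rm(i)} $\mu'(\RR^n)\le C\,\CC_\mu(H)$, and $\lambda_Q^{p-1}=\mu'(2Q)\ell^{p-n}$ for $Q\in\QQ(H)$. In particular, the system is bounded.\\
{\rm(ii)} $\EE_{\ell/8}(\mu'|_{2Q})\le\mu'(2Q)$ for $Q\in\QQ(H)$.\\
{\rm(iii)} $\Phi=0$ on $H$, and the closed set $H'=\{\Phi\le1\}$ satisfies $\CC_\mu(H')\le C_0\,\CC_\mu(H)$, where $C_0\ge1$.
\end{proposition}

\begin{proof}
A minimizing sequence $c^j$ has a subsequence that converges coordinatewise to some $c$. Since $\EE_1(\mu)<\infty$, H\"older's inequality shows that the tails of $\sum_Q c^j_Q\,\mu(2Q)$ are uniformly small. Thus $Pc^j\to Pc$ in $L^1(\mu)$, and $c$ is a minimizer. Varying one coordinate gives
\begin{equation}\label{EL}
c_Q^{s-1}\ell^{n-ps}=\mu'(2Q),\qquad Q\in\QQ(H).
\end{equation}
(If $c_Q=0$, the one-sided condition forces $\mu'(2Q)=0$.) This is the formula for $\lambda_Q$. It also gives $\|c\|^s=\int Pc\,d\mu'$. Hence $\mu'(\RR^n)=\|c\|^s+\int(1-Pc)_+^2d\mu$, and (i) follows.

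Let $Q\in\QQ(H)$ and $\sigma=\mu'|_{2Q}$. If $\ell(Q')\le\ell/8$ and $2Q'$ meets $2Q$, then $3Q'\subset3Q$, so $Q'\in\QQ(H)$. By \eqref{EL},
$$\EE_{\ell/8}(\sigma)\le\sum_{Q'}c_{Q'}\sigma(2Q')=\int Pc\,d\sigma\le\sigma(\RR^n),$$
because $Pc<1$ $\mu'$-a.e. This proves (ii).

Clearly $\Phi=0$ on $H$. Fix a power of two $A\ge16\sqrt n$. For $Q'\in\QQ(H')$, let $c'_{Q'}=3\sum c_Q$, where the sum is over the cubes $Q$ with $\ell(Q)=A\,\ell(Q')$ and $2Q\cap Q'\ne\emptyset$. Then $\|c'\|\le C\|c\|$.

Suppose that $Pc(x)\ge\frac12$. Then $x\notin H'$. Let $y\in H'$ be a point nearest to $x$, and let $d=|x-y|$. If $x\in2Q$ and $\ell\ge4d$, then $y\in\frac52Q$. So these cubes contribute at most $\Phi(y)/8\le\frac18$ to $Pc(x)$, and the cubes with $\ell<4d$ contribute at least $\frac38$. For each of the latter, the cube $Q'\ni x$ of side $\ell/A$ satisfies $3Q'\subset B_d(x)$, and hence belongs to $\QQ(H')$. Therefore $Pc'(x)\ge1$. It follows that $(1-Pc')_+^2\le4(1-Pc)_+^2$ everywhere, which proves (iii).
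\end{proof}

\section{Estimates for solutions}

We fix $\tau>0$ so small that
$$\gamma=(p-1)(1+\tau)<q,\qquad\gamma_1=\frac{\kappa\gamma}{q-\gamma}<\frac{n(p-1)}{n-p}.$$
Note that $\gamma_1\ge\gamma$. We also fix $N\ge2$ such that $N-p\ge N\max\{\gamma/q,\,2-p\}$.

If $U\in W^{1,p}_\loc\cap L^\infty_\loc$ and $LU+U^q=\mu\ge0$, then $\mu$ lies locally in $W^{-1,p'}$. Thus bounded, compactly supported functions in $W^{1,p}$ are admissible test functions. They are integrated against $\mu$ through their quasicontinuous representatives.

\begin{proposition}\label{cutoff}
Let $U\ge0$ be a locally bounded weak solution of $LU+U^q=\mu$ in an open set $\Omega$. Let $z=(U-\ep)_+$, where $\ep\ge0$. Take a bounded cutoff system such that $z\eta$ has compact support in $\Omega$, and set
$$W(E)=\int_{E\cap\{\eta>0\}}w^q\,dx,\qquad M=W(\Omega)+\int\eta^Nd\mu.$$
Then, with $\delta_0=(1-\gamma/q)/p$ and for every measurable $E\subset\Omega$,
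$$\int z^q\eta^Ndx\le CM,\qquad\int_E|\nabla z|^{p-1}|\nabla\eta^N|\,dx\le CM^{1-\delta_0}W(E)^{\delta_0}.$$
\end{proposition}

\begin{proof}
We may assume $M<\infty$. Let $I(E)=\int_E|\nabla z|^{p-1}\eta^{N-1}\rho\,dx$, which is finite, and let $Y=I(\Omega)+M$. Test the equation with $\min\{z/\delta,1\}\eta^N$ and let $\delta\to0$. This gives $\int z^q\eta^N\le CY$.

Next test with $T_i(z)\zeta_i^p\eta^N$, where $T_i(z)=1-(1+z/\lambda_i)^{-\tau}$, and sum over $i$. Since $0\le T_i\le1$, and $\Phi\le1$ on $\{\eta>0\}$, we obtain
$$\sum_i\int T_i'(z)|\nabla z|^p\zeta_i^p\eta^Ndx\le CY.$$
By \eqref{geom}, almost everywhere,
$$\sum_iT_i'(z)^{1-p}|\nabla\zeta_i|^p\le C\sum_{i:\,\zeta_i>0}\lambda_i^q(1+z/\lambda_i)^\gamma\le C(w^q+z^\gamma w^{q-\gamma}).$$
Applying H\"older's inequality twice, and using $N-p\ge N\gamma/q$, we find
\begin{align*}
I(E)&\le CY^{1/p'}\Big(\int_E\eta^{N-p}(w^q+z^\gamma w^{q-\gamma})\,dx\Big)^{1/p}\\
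&\le CY^{1/p'}\big(Y^{\gamma/q}W(E)^{1-\gamma/q}\big)^{1/p}=CY^{1-\delta_0}W(E)^{\delta_0}.
\end{align*}
For $E=\Omega$ this implies $Y\le CM$, and both estimates follow.
\end{proof}

We now collect some standard facts; see \cite{HKM} and \cite{Tr}. Suppose that $u\ge0$ solves $Lu+u^q=0$ in $B_{3r}(x)$. Proposition \ref{cutoff}, with the single function $\zeta=\dist(\cdot,B_r(x))/r$, gives $\int_{B_r(x)}u^q\le Cr^{n-ps}$. The local maximum estimate for subsolutions then yields the Keller--Osserman bound
\begin{equation}\label{KO}
u(x)\le Cr^{-p/\kappa}.
\end{equation}
Consequently, every sequence of nonnegative solutions in an open set has a subsequence that converges to a solution, locally uniformly and in $W^{1,p}_\loc$.

If $v\ge0$ is bounded and $Lv+v^q\ge0$ in $B_{2r}$, then $y=\min\{v,\delta\}$ satisfies $Ly+\delta^\kappa y^{p-1}\ge0$. Hence the weak Harnack inequality \cite{Tr} gives
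\begin{equation}\label{WH}
\Big(\avg_{B_r}y^{\gamma_1}\Big)^{1/\gamma_1}\le C(A)\essinf_{B_r}y\qquad\text{if }r^p\delta^\kappa\le A.
\end{equation}
Here $\avg$ denotes the mean value with respect to Lebesgue measure.

By a \emph{bounded solution with data $\mu$} we mean a nonnegative function $U\in W^{1,p}_\loc(\RR^n)\cap L^\infty(\RR^n)$ such that $LU+U^q=\mu$, where $\mu$ is a measure with compact support. By \eqref{KO}, $U$ tends to zero at infinity. By the Caccioppoli inequality, $\mu(B_r)\le C_\mu r^{n-p}$.

We will use the estimate of \cite[Theorem 2.1]{PV}, which rests on \cite{KM}: if $y\in W_0^{1,p}(B_R)$ and $Ly=\sigma\ge0$, then $y\le C\,\W^{4R}\sigma$.

Let $\sigma$ be a compactly supported measure that either has bounded density, or is dominated by the data of a bounded solution $U$. As $R\to\infty$, the solutions of $Lz+z^q=\sigma$ in $W^{1,p}_0(B_R)$ increase to a bounded solution $z=S\sigma$ with data $\sigma$. By the comparison principle, $S$ is monotone, and $S\sigma\le U$ in the second case. Comparing with $y$ and testing with truncations of $z$, we get, for all $l>0$,
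\begin{equation}\label{apriori}
z\le C\,\W\sigma,\qquad\int z^q\,dx\le\sigma(\RR^n),\qquad\int_{\{z<l\}}|\nabla z|^pdx\le Cl\,\sigma(\RR^n).
\end{equation}

\begin{lemma}\label{lower}
Let $v$ be a bounded solution whose data dominate a measure $\sigma$ carried by a ball $B_r$. Suppose that $\int(\W^{8r}\sigma)^qdx\le A\,\sigma(B_r)$. Then
$$v\ge c(A)\big(\sigma(B_r)\,r^{p-n}\big)^{\frac1{p-1}}\quad\text{a.e. on }B_r.$$
\end{lemma}

\begin{proof}
The substitution $v\mapsto r^{p/\kappa}v(rx)$ reduces the lemma to the case $r=1$. Let $m=\sigma(B_1)>0$. Since $\W^8\sigma\ge c\,m^{1/(p-1)}$ on $B_1$, the hypothesis gives $m\le C(A)$.

Let $z\in W^{1,p}_0(B_2)$ solve $Lz+z^q=\ep\sigma$, where $0<\ep\le1$. Then $0\le z\le v$ and $z\le C\,\W^8(\ep\sigma)$. Therefore $\int z^q\le CA\ep^{s'}m\le\ep m/2$ for a suitable $\ep=\ep(A)$. Put $y=(\ep m)^{-1/(p-1)}z$. Testing with a smooth function equal to one on $B_1$, and with truncations of $z$, we obtain
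$$\int|\nabla y|^{p-1}dx\ge c,\qquad\int_{\{y<l\}}|\nabla y|^pdx\le Cl\quad(l>0).$$
The second inequality bounds $|\nabla y|^{p-1}$ in $L^{\frac n{n-1},\infty}$ \cite[Lemmas 4.1, 4.2]{BBG}. Hence
$$c\le Cl^{1/p'}+C|\{y\ge l\}|^{1/n},$$
and so $|\{y\ge l_0\}|\ge c$ for some constant $l_0>0$. It remains to apply \eqref{WH} to $v$ on $B_2$, with $\delta=l_0(\ep m)^{1/(p-1)}$.
\end{proof}

Now let $u\in\UU(K)$ and $l>0$. Choose $\psi_j\in C_0^\infty(\RR^n)$ with $0\le\psi_j\le1$, $\psi_j=1$ near $K$, and $\psi_j\to0$ in $W^{1,p}$. Testing with $(l-u)_+(1-\psi_j)^p\psi^p$, where $0\le\psi\in C^\infty_0$, shows that $u^l=\min\{u,l\}$ belongs to $W^{1,p}_\loc(\RR^n)$. This function is a supersolution off $K$. Multiplying test functions by $1-\psi_j$, we see that it is a supersolution in $\RR^n$. Thus $u^l$ is a bounded solution, and its data $\mu^l$ are supported in $K\cup\{u\ge l\}$. By \eqref{KO}, these sets shrink to $K$ as $l\to\infty$.

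For bounded, compactly supported $\xi\in W^{1,p}(\RR^n)$, we write
$$\Lambda_u(\xi)=\int\A(\nabla u)\cdot\nabla\xi\,dx+\int u^q\xi\,dx,$$
provided that $|\nabla u|^{p-1}|\nabla\xi|$ and $u^q\xi$ are integrable. Testing with $(1-\psi_j)\xi$ gives
\begin{equation}\label{zero}
\Lambda_u(\xi)=0\qquad\text{if }\xi=0\text{ a.e. on }\{u\ge l\}\text{ for some }l.
\end{equation}

\begin{lemma}\label{mono}
Let $z,u\in\UU(K)$ with $z\le u$, and let $\xi\ge0$. If $\Lambda_z(\xi)$ and $\Lambda_u(\xi)$ are defined, then $\Lambda_z(\xi)\le\Lambda_u(\xi)$.
\end{lemma}

\begin{proof}
Let $0<a<1$ and $\psi=(1-(u-az)/l)_+$. This function vanishes where $u\ge l/(1-a)$, so $\Lambda_u(\xi\psi)=\Lambda_z(\xi\psi)=0$ by \eqref{zero}. Put $X=\A(\nabla u)-\A(a\nabla z)$. Then $X\cdot\nabla\psi\le0$ by monotonicity, and hence
$$\int\psi\,\big[X\cdot\nabla\xi+(u^q-a^{p-1}z^q)\xi\big]dx=-\int\xi\,X\cdot\nabla\psi\,dx\ge0.$$
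Let $l\to\infty$, and then $a\to1$.
\end{proof}

\section{Approximation by moderate solutions}

The following theorem is the core of the paper. Its constants do not depend on $U$, $\mu$, or $H$.

\begin{theorem}\label{thin}
Let $U$ be a bounded solution with data $\mu$, and let $H$ be a nonempty closed set. There are Borel functions $0\le h_1\le h_2\le\dots\le1$ such that
$$\int h_J\,d\mu\le C^J\,\CC_\mu(H)$$
and the following holds. If $v$ is a bounded solution whose data dominate $h_J\mu$, then for every $A>1$,
\begin{equation}\label{thinest}
\int_{H\cap\{U>Av\}}U^q\,dx\le C(A)\,2^{-J}\,\CC_\mu(H).
\end{equation}
\end{theorem}

We need two elementary inequalities. For $a,b\in\RR^n$, let
$$D=(\A(a)-\A(b))\cdot(a-b),\qquad e=(2-p)_+<1.$$
Then for all $k\ge1$ and $\delta>0$,
\begin{align}
k|b|^{p-1}|a-b|&\le\delta|b|^p+C(\delta)\,k^2D,\label{E1}\\
k|\A(a)-\A(b)|&\le C|b|^{p-1}+C\,k^{e/p}(k^2D)^{1/p'}.\label{E2}
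\end{align}
To see this, put $R=|a|+|b|$ and $d=|a-b|$. If $kd\le\delta|b|$, then \eqref{E1} is clear. Otherwise $R\le C(\delta)kd$, and \eqref{E1} follows from \eqref{A1}. If $kd\le|b|$, then $R\asymp|b|$, and \eqref{E2} follows from \eqref{A2}. Otherwise $d\le R\le3kd$, and \eqref{E2} follows from \eqref{A1}, \eqref{A2}, and the identity
$$kR^{p-2}d=(k^2R^{p-2}d^2)^{1/p'}\big(R/(kd)\big)^{(p-2)/p}.$$

\begin{proof}[Proof of Theorem \ref{thin}]
\emph{Step 1. Choice of $h_J$.} Let $H_0=H$ and $H_{j+1}=H_j'$, in the notation of Proposition \ref{equil}. Let $c^j$, $\mu'_j$, $\eta_j$, $w_j$ be the objects associated with $H_j$. The sets $H_j$ increase, and
$$\eta_j=1\text{ on }H_j,\qquad\operatorname{supp}\eta_j\subset H_{j+1},\qquad\CC_\mu(H_j)\le C_0^j\,\CC_\mu(H).$$
Define $h_J=\max_{0\le j\le J}(1-Pc^j)_+$. Then $h_J=1$ on $H_J$, and the bound for $\int h_Jd\mu$ follows from Proposition \ref{equil}(i).

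Apply Proposition \ref{cutoff} to $(U-\ep)_+$ and $\eta_J$, and let $\ep\to0$. Since $\eta_J^N\le(1-Pc^J)_+^2$ and $\int w_J^q\le C\|c^J\|^s$, we obtain
\begin{equation}\label{top}
\int_{H_J}U^q\,dx\le C\,C_0^J\,\CC_\mu(H).
\end{equation}

Let $v$ be as in the theorem, and let $j<J$. The data of $v$ dominate $\mu_j'$. For $Q\in\QQ(H_j)$, take $\sigma=\mu_j'|_{2Q}$ and a ball of radius $2\sqrt n\,\ell$ containing $3Q$. By Proposition \ref{equil}(ii) and \eqref{wolff}, Lemma \ref{lower} applies. Together with Proposition \ref{equil}(i), it shows that $v\ge c\lambda_Q$ a.e. on $3Q$. Therefore
\begin{equation}\label{dom}
w_j\le Cv\quad\text{a.e.}
\end{equation}

\emph{Step 2. An inequality for the ratio.} Let $\theta=A^{(p-1)/2}>1$, $\ep>0$, and $m\ge2$. Set
$$V=v+\ep,\qquad t=(U/V)^{p-1},\qquad g(t)=t^{s'}(1-\theta/t)_+^m.$$
Then $g(t)$ has compact support, and $gV^q=U^q(1-\theta/t)_+^m\le U^q$. On the set $\{t>\theta\}$ put
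$$a=\frac{\nabla U}U,\qquad b=\frac{\nabla V}V,\qquad k=\frac{tg'}g=s'+my,\qquad\text{where }y=\frac\theta{t-\theta}.$$
All integrals in Steps 2 and 3 are taken over this set. A computation gives
$$t^2g''/g=s'(s'-1)+2(s'-1)my+m(m-1)y^2\ge c\,k^2.$$
Let $\Theta=k(t^{s'-1}-1)$. Then $\Theta\ge c(\theta)k$. Since $k\ge\max\{1,m/t\}$, we also have
$$\Theta_m:=\inf_{t>\theta}\Theta\to\infty\quad\text{as }m\to\infty.$$
In Steps 2 and 3 the constants may depend on $\theta$, but not on $m$, $\ep$, or $j$.

Fix $j<J$, and drop the index $j$ from the cutoff system. On the support of $\eta$ we have $h_J=1$, and so $LV+V^q\ge\mu$ there. Test the equation for $U$ with $g'\eta^N$, test the inequality for $V$ with $(tg'-g)\eta^N\ge0$, and subtract. The terms containing $\mu$ add up to
$$\int\big(g-(t-1)g'\big)\eta^Nd\mu\le0,$$
because $g$ is convex and $g(1)=0$. We have $\nabla t=(p-1)t(a-b)$, $\A(\nabla U)=tV^{p-1}\A(a)$, and $\A(\nabla V)=V^{p-1}\A(b)$. Consequently
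\begin{multline}\label{ratio}
\int\big[(p-1)t^2g''V^{p-1}D+g(1+\Theta)V^q\big]\eta^Ndx\\
\le-\int gV^{p-1}\big[\A(b)+k(\A(a)-\A(b))\big]\cdot\nabla\eta^Ndx.
\end{multline}
Introduce the finite quantities
\begin{align*}
X&=\int g\,\Theta V^q\eta^Ndx,&Y&=\int gV^{p-1}k^2D\,\eta^Ndx,\\
I&=\int gV^{p-1}|b|^{p-1}\eta^{N-1}\rho\,dx,&Z&=\int_{H_{j+1}}gV^qdx.
\end{align*}
By \eqref{geom} and \eqref{dom}, $\rho^p\le CV^\kappa$ on $\{\eta>0\}$. Thus \eqref{ratio}, \eqref{E2}, and Young's inequality give
$$X+Y\le CI+C\int gV^qk^e\eta^{N-p}dx.$$
Since $e<1$ and $N-p\ge Ne$, we have $k^e\eta^{N-p}\le\delta k\eta^N+C(\delta)$. Recalling that $k\le C\Theta$, we conclude that
\begin{equation}\label{XY}
X+Y\le C(I+Z).
\end{equation}

\emph{Step 3. Estimate of $I$.} Let $\vartheta_i=(\lambda_i/V)^\tau$. By \eqref{dom}, $\vartheta_i\le C$ a.e. on $\{\zeta_i>0\}$. Testing $LV+V^q\ge0$ with $g\,\vartheta_i\zeta_i^p\eta^N$, we get
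\begin{multline*}
\alpha\tau\int gV^{p-1}|b|^p\vartheta_i\zeta_i^p\eta^Ndx\le\int gV^q\vartheta_i\zeta_i^p\eta^Ndx\\
+\beta\int gV^{p-1}|b|^{p-1}\vartheta_i\big[(p-1)k|a-b|\,\zeta_i^p\eta^N+|\nabla(\zeta_i^p\eta^N)|\big]dx.
\end{multline*}
Apply \eqref{E1} with a small $\delta$, absorb the resulting term in the left-hand side, and sum over $i$. Using \eqref{XY}, we obtain
$$\sum_i\int gV^{p-1}|b|^p\vartheta_i\zeta_i^p\eta^Ndx\le C(Z+Y+I)\le C(I+Z).$$
Since $\tau(p-1)<\kappa$, it follows from \eqref{geom} and \eqref{dom} that
$$\sum_i\vartheta_i^{1-p}|\nabla\zeta_i|^p\le V^{\tau(p-1)}\sum_{i:\,\zeta_i>0}\lambda_i^{\kappa-\tau(p-1)}\le CV^\kappa.$$
H\"older's inequality now gives $I\le C(I+Z)^{1/p'}Z^{1/p}$. Hence $I\le CZ$, and $X\le CZ$ by \eqref{XY}. Since $\eta=1$ on $H_j$, this means that
$$\int_{H_j}gV^qdx\le\frac C{\Theta_m}\int_{H_{j+1}}gV^qdx.$$

\emph{Step 4. Iteration.} Choose $m=m(A)$ so that $C/\Theta_m\le1/(2C_0)$. Iterating the last inequality from $j=0$ to $j=J-1$, and using \eqref{top}, we find
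$$\int_HU^q(1-\theta/t)_+^m\,dx\le(2C_0)^{-J}\int_{H_J}U^qdx\le C\,2^{-J}\CC_\mu(H).$$
Let $\ep\to0$. On $\{U>Av\}$, the limit of $1-\theta/t$ is at least $1-1/\theta$. This proves \eqref{thinest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u\in\UU(K)$, and let $u^l=\min\{u,l\}$, with data $\mu^l$. Put $H^i=\{x:\dist(x,K)\ge1/i\}$. For large $l$, the measure $\mu^l$ is supported within distance $1/(2i)$ of $K$. We can cover this neighborhood by finitely many cubes of $\QQ(H^i)$ and take $c_Q=1$ for these cubes. Hence
$$\CC_{\mu^l}(H^i)\le M_i\qquad\text{for all large }l,$$
where $M_i$ does not depend on $l$.

Let $h_J^{l,i}$ be the functions given by Theorem \ref{thin} for $U=u^l$ and $H=H^i$. Define
$$v_{l,J}=S\Big(\max_{i\le J}h_J^{l,i}\,\mu^l\Big).$$
Then $v_{l,J}\le v_{l,J+1}\le u^l$. For fixed $J$ and large $l$, \eqref{apriori} gives $\int v_{l,J}^q\,dx\le C^J\sum_{i\le J}M_i$.

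By a diagonal argument there is a sequence $l\to\infty$ along which, for every $J$, the functions $v_{l,J}$ converge locally uniformly off $K$ to some $v_J\in\UU(K)$. Each $v_J$ is moderate by Fatou's lemma, and $v_J\le v_{J+1}\le u$. Passing to the limit in \eqref{thinest}, again by Fatou's lemma, we get
$$\int_{H^i\cap\{u>Av_J\}}u^q\,dx\le C(A)\,2^{-J}M_i,\qquad J\ge i.$$
The limit $v=\lim_Jv_J$ belongs to $\UU(K)$, and it satisfies $v\le u\le Av$ on $H^i$ for all $i$ and all $A>1$. Thus $v=u$.
\end{proof}

\section{Moderate solutions}\label{moderate}

Let $u\in\UU(K)$ be moderate, and let $B$ be a ball containing $K$. Apply \eqref{zero} to $(l-u)_+\psi$, where $0\le\psi\in C_0^\infty$ and $\psi=1$ on $B$. This gives
\begin{equation}\label{level}
\int_{B\cap\{u<l\}}|\nabla u|^pdx\le C_ul,\qquad l>0.
\end{equation}
Summing over dyadic levels, we see that $\int_B|\nabla u|^pl^{-1}(1+u/l)^{-1-\tau}dx\le CC_u$. By H\"older's inequality, for all measurable $\varphi\ge0$ and all $l>0$,
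\begin{equation}\label{flux}
\int_B|\nabla u|^{p-1}\varphi\,dx\le CC_u^{1/p'}\Big(l^{p-1}\int_B(1+u/l)^\gamma\varphi^pdx\Big)^{1/p}.
\end{equation}
In particular, $|\nabla u|^{p-1}\in L^1_\loc(\RR^n)$. By Lemma \ref{mono} with $z=0$, the distribution $\Lambda_u$ is nonnegative. It is therefore a finite measure on $K$, which we call the \emph{trace} of $u$.

By dominated convergence, $\mu^l$ converges weakly to the trace. Applying Proposition \ref{cutoff} to $u^l$ and letting $l\to\infty$, we see that it holds for $z=u$, with $\mu$ the trace, whenever $\eta$ has compact support.

\begin{proposition}\label{compare}
If $u,v\in\UU(K)$ are moderate and their traces satisfy $\mu\le\nu$, then $u\le v$.
\end{proposition}

\begin{proof}
Fix $\ep>0$, and let $V=v+\ep$ and $t=(u/V)^{p-1}$. Let $g$ be a smooth convex function with $g=0$ on $[0,1]$, $g''>0$ on $(1,2)$, and $g''=0$ on $[2,\infty)$. Put
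$$f_1=g'(t),\qquad f_2=tg'(t)-g(t).$$
These functions are bounded and have compact support, and $0\le f_1\le f_2$. In this proof, constants may depend on $u,v,\ep$, and $g$. With $a=\nabla u/u$, $b=\nabla V/V$, and $D$ as before, the computation that led to \eqref{ratio} gives
\begin{equation}\label{pointwise}
\A(\nabla u)\cdot\nabla f_1-\A(\nabla v)\cdot\nabla f_2+u^qf_1-v^qf_2\ge\Pi+\Gamma,
\end{equation}
where
$$\Pi=(p-1)t^2g''V^{p-1}D\ge0,\qquad\Gamma=V^q\big(g+tg'(t^{s'-1}-1)\big)\ge0.$$
Since $\Gamma>0$ where $t>1$, it suffices to show that $\Gamma=0$ a.e. We would like to use $f_1$ and $f_2$ as test functions, but they need not have limits on $K$.

\emph{Step 1. The gradients of $f_i$.} For $l>2\ep$, let $O=O_l$ be the bounded open set of points $x\in\RR^n$ at which $\liminf_{y\to x,\,y\notin K}(u+V)(y)>l$. Off $K$ it coincides with $\{u+V>l\}$, and $|O_l|\to0$ as $l\to\infty$.

We have $|\nabla f_i|\le Cg''|a-b|$. On the set $\{1<t<2\}$ we have $u\asymp V\ge\ep$, so \eqref{level} gives
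\begin{equation}\label{ab}
\int_{\{1<t<2\}}(|a|+|b|)^pdx<\infty,\qquad\int_{O\cap\{1<t<2\}}(|a|+|b|)^pdx\le Cl^{1-p}.
\end{equation}
As $K$ has zero $p$-capacity, it follows that $f_i\in W^{1,p}(\RR^n)$.

Let $\psi=\min\{1,(2-(u+V)/l)_+\}$. By \eqref{zero}, $\Lambda_u(f_1\psi)=\Lambda_v(f_2\psi)=0$. Hence, by \eqref{pointwise} and \eqref{level},
$$\int\psi\,\Pi\,dx\le\frac Cl\int_{\operatorname{supp}f_2\cap\{u+V<2l\}}(|\nabla u|^p+|\nabla v|^p)\,dx\le C.$$
Letting $l\to\infty$, we see that $\Pi\in L^1$. By \eqref{A1}, $|a-b|^p\le\delta(|a|+|b|)^p+C(\delta)D$ for every $\delta>0$. Together with \eqref{ab}, this gives
$$l^{p-1}\int_O|\nabla f_i|^pdx\le C\delta+C(\delta)\int_O\Pi\,dx.$$
Therefore
\begin{equation}\label{small}
l^{p-1}\int_{O_l}|\nabla f_i|^pdx\to0\quad\text{as }l\to\infty.
\end{equation}

\emph{Step 2. Smoothing.} For $0<\delta<\frac14l^{-\kappa/p}$, define
$$r(x)=\max\Big\{\delta,\ \tfrac14\min\{\dist(x,O^c),\,l^{-\kappa/p}\}\Big\},\qquad\tilde f_i(x)=\avg_{B_{r(x)}(x)}f_i.$$
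The function $r$ is Lipschitz with constant $\frac14$. The functions $\tilde f_i$ are Lipschitz, have compact support, and satisfy
\begin{equation}\label{tilde}
|\nabla\tilde f_i(x)|\le\frac C{r(x)},\qquad|\nabla\tilde f_i(x)|^p\le C\avg_{B_{r(x)}(x)}|\nabla f_i|^p.
\end{equation}
Since $0\le\tilde f_1\le\tilde f_2$ and $\mu\le\nu$, we have $\Lambda_u(\tilde f_1)\le\Lambda_v(\tilde f_2)$.

On $O^c$ we have $r=\delta$. Thus $\tilde f_i\to f_i$ and $\nabla\tilde f_i\to\nabla f_i$ in $L^p(O^c)$ as $\delta\to0$. On the same set, $u$ and $v$ are bounded and their gradients are locally in $L^p$. Hence \eqref{pointwise} yields
\begin{multline}\label{outside}
\int_{O^c}\Gamma\,dx\le C\int_Ov^qdx\\
+C\limsup_{\delta\to0}\int_O\big(|\nabla u|^{p-1}|\nabla\tilde f_1|+|\nabla v|^{p-1}|\nabla\tilde f_2|\big)dx.
\end{multline}
It remains to show that the right-hand side tends to zero as $l\to\infty$. The two gradient terms are treated in the same way, so we consider the first and write $f=f_1$.

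\emph{Step 3. The error on $O$.} By \eqref{flux}, it is enough to estimate
$$Y=l^{p-1}\int_O(1+u/l)^\gamma|\nabla\tilde f|^pdx.$$
Let $R=r^{-p/\kappa}\ge l$ and $F=(1+\min\{u,R\}/l)^{\gamma_1}$. Where $u\le R$, we have $(1+u/l)^\gamma\le F$. Where $u>R$, Young's inequality and the bound $|\nabla\tilde f|^p\le CR^\kappa$ give
\begin{align*}
l^{p-1-\gamma}u^\gamma|\nabla\tilde f|^p&\le u^q+\big(l^{p-1-\gamma}|\nabla\tilde f|^p\big)^{\frac q{q-\gamma}}\\
&\le u^q+Cl^{p-1}(R/l)^{\gamma_1}|\nabla\tilde f|^p.
\end{align*}
If $|x-y|<r(x)$, then $r(x)\asymp r(y)$ and $|x-y|<2r(y)$. So \eqref{tilde} and Fubini's theorem give
$$Y\le C\int_Ou^qdx+Cl^{p-1}\int|\nabla f(y)|^p\Big(\avg_{B_{2r(y)}(y)}F\chi_O\Big)dy.$$

We claim that the mean value here is bounded by a constant independent of $y$, $l$, and $\delta$. Note that $R\le CR(y)$ on $B_{2r(y)}(y)$. If $r(y)=\frac14l^{-\kappa/p}$, then $F\le C$ on this ball. Otherwise $B_{5r(y)}(y)$ meets $O^c$, so the essential infimum of $u$ on it is at most $l$. The claim then follows from \eqref{WH}, applied to $\min\{u,CR(y)\}$.

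For a.e. $y\notin O$, the mean value tends to zero as $\delta\to0$, by Lebesgue's differentiation theorem. Consequently,
$$\limsup_{\delta\to0}Y\le C\int_Ou^qdx+Cl^{p-1}\int_O|\nabla f|^pdx.$$
By \eqref{small}, this tends to zero as $l\to\infty$. Thus \eqref{outside} gives $\Gamma=0$ a.e., that is, $u\le v+\ep$.
\end{proof}

We need two lemmas on passing to the limit.

\begin{lemma}\label{limit1}
Let $u_j\in\UU(K)$ be moderate, with traces $\mu_j$, and suppose that $u_j\to u$ locally uniformly off $K$. Let $\eta_j$, $w_j$ come from bounded cutoff systems. Assume that the $\eta_j$ are supported in a fixed ball, that $\eta_j\to\eta$ in $W^{1,p}$, that the functions $w_j^q\chi_{\{\eta_j>0\}}$ are equi-integrable, and that $\sup_j\int\eta_j^Nd\mu_j<\infty$. Then $\Lambda_u(\eta^N)$ is defined, and
$$\Lambda_u(\eta^N)\le\liminf_j\int\eta_j^Nd\mu_j.$$
If $u_j=u$ for all $j$, then $\int\eta_j^Nd\mu_j\to\Lambda_u(\eta^N)$.
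\end{lemma}

\begin{proof}
We have $\int\eta_j^Nd\mu_j=\Lambda_{u_j}(\eta_j^N)$. The functions $|\nabla u_j|^{p-1}|\nabla\eta_j^N|$ are equi-integrable by Proposition \ref{cutoff}, and $\nabla u_j\to\nabla u$ locally in measure. So the gradient terms converge by Vitali's theorem. For the terms $\int u_j^q\eta_j^N$ we use Fatou's lemma, or dominated convergence if $u_j=u$.
\end{proof}

\begin{lemma}\label{limit2}
Let $\mu_j$ be measures of finite energy whose supports shrink to $K$, and let $\mu$ be a measure on $K$ such that $\G_p\mu_j\to\G_p\mu$ in $L^{s'}$. Let $z_j$ be a bounded solution with data $\mu_j$, or a moderate solution with trace $\mu_j$, and suppose that it satisfies \eqref{apriori} with $\sigma=\mu_j$. Then a subsequence converges off $K$ to a moderate solution with trace $\mu$, which satisfies \eqref{apriori} with $\sigma=\mu$.
\end{lemma}

\begin{proof}
The measures $\mu_j$ converge weakly to $\mu$, and their masses converge. A subsequence of $\{z_j\}$ converges off $K$ to some $z\in\UU(K)$, and \eqref{apriori} passes to the limit.

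For $r\le1$ we have $\I^r\mu_j\le C\,\G_p\mu_j$ and $\int\I^r\mu_j\,dx\le Cr^p\mu_j(\RR^n)$. Since the functions $(\G_p\mu_j)^{s'}$ are equi-integrable, $\sup_j\int(\I^r\mu_j)^{s'}dx\to0$ as $r\to0$. Moreover $z_j\le C\,\W^r\mu_j+C(r)$, uniformly in $j$. By \eqref{wolff}, the functions $z_j^q$ are locally equi-integrable. The same holds for $|\nabla z_j|^{p-1}$, by \eqref{apriori} and \eqref{flux}. We may therefore pass to the limit in the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We first show that the trace $\mu$ of a moderate solution $u$ belongs to $\MM(K)$. Let $F\subset K$ be compact, with $\Cp(F)=0$. By \eqref{cap} and compactness, there are finitely supported sequences $c^j$ with $Pc^j\ge\frac12$ on $F$ and $\|c^j\|\to0$. Add $\zeta=\dist(\cdot,B)$ to the associated systems, where $B$ is a ball containing $K$. Then $\eta_j=0$ on $F$. By Lemma \ref{system}, \eqref{pair}, and \eqref{geom}, $\eta_j\to\eta=(1-\zeta^p)_+$ in $W^{1,p}$. Lemma \ref{limit1} gives
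$$\mu(K)=\Lambda_u(\eta^N)=\lim_j\int\eta_j^Nd\mu\le\mu(K\setminus F).$$
Thus $\mu(F)=0$.

Uniqueness and the assertion about order follow from Proposition \ref{compare} and Lemma \ref{mono}. To prove existence, suppose first that $\mu$ has finite energy. Apply Lemma \ref{limit2} to mollifications $\mu_j$ of $\mu$ and to $z_j=S\mu_j$. This produces $u_\mu$, and shows that it satisfies \eqref{apriori}.

For general $\mu\in\MM(K)$, take measures $\mu_j\uparrow\mu$ of finite energy. By Proposition \ref{compare} and \eqref{KO}, the solutions $u_{\mu_j}$ increase to some $u\in\UU(K)$. By \eqref{apriori}, $u$ is moderate. Monotone convergence and \eqref{flux} allow us to pass to the limit in the equation, so the trace of $u$ is $\mu$.
\end{proof}

\section{Fine traces}

\begin{proposition}\label{order}
Let $\nu_j\in\MM(K)$, $\nu_j\uparrow\nu$, and $u=\lim_ju_{\nu_j}$. For $\mu\in\MM(K)$, the following statements are equivalent.\\
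{\rm(i)} $u_\mu\le u$.\\
{\rm(ii)} $\mu(O)\le\nu(O)$ for every quasi-open set $O$.
\end{proposition}

\begin{proof}
By Theorem \ref{T2} and \eqref{KO}, the limit $u$ exists and belongs to $\UU(K)$. If $\mu_j\uparrow\mu$ are measures of finite energy, then $u_{\mu_j}\uparrow u_\mu$, as was shown above. So we may assume that $\mu$ has finite energy.

\smallskip
\noindent\emph{Proof of} (i)$\Longrightarrow$(ii). Let $O$ be quasi-open, with $\nu(O)<\infty$, and let $F\subset O$ be compact and nonempty. Given $\ep>0$, choose an open set $G$ with $\Cp(G)<\ep$ such that $O\cup G$ is open. By \eqref{cap}, there is a sequence $c$ with $Pc\ge1$ on $G$ and $\|c\|^s\le C\ep$. Add $\zeta=\dist(\cdot,F)/r$ to the associated system, where $r$ is so small that the $r$-neighborhood of $F$ lies in $O\cup G$. The resulting function $\eta$ satisfies $\eta\le\chi_O$. Since $\zeta=0$ on $F$, Lemma \ref{system} and \eqref{pair} give
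\begin{equation}\label{inner}
\int\eta^Nd\mu\ge\mu(F)-C\ep^{1/s}\EE_1(\mu)^{1/s'}.
\end{equation}

Let $\eta_j$ correspond to the bounded subsystem that consists of $\zeta$ and the pairs with $\lambda_i\le l_j$, where $l_j\uparrow\infty$. Then $\eta_j\downarrow\eta$ everywhere. At almost every point $w<\infty$, so $\nabla\eta_j$ is eventually constant there. Since $|\nabla\eta_j|^p\le Cw^\kappa$, it follows that $\eta_j\to\eta$ in $W^{1,p}$. Each $\nu_j$ is finite, so we can let $l_j$ grow so fast that
$$\int\eta_j^Nd\nu_j\le\nu(O)+1/j.$$
Apply Lemma \ref{limit1} to the constant sequence $u_\mu$ and to the sequence $u_{\nu_j}$. Together with Lemma \ref{mono}, this gives
$$\int\eta^Nd\mu=\Lambda_{u_\mu}(\eta^N)\le\Lambda_u(\eta^N)\le\nu(O).$$
Letting $\ep\to0$ in \eqref{inner}, we get $\mu(F)\le\nu(O)$. Hence $\mu(O)\le\nu(O)$.

\smallskip
\noindent\emph{Proof of} (ii)$\Longrightarrow$(i). Let $\mathcal S$ be the convex set of measures $\sigma$ of finite energy such that $\sigma\le\nu_j$ for some $j$. We claim that $\G_p\mu$ lies in the closure of $\G_p\mathcal S$ in $L^{s'}$. If not, the Hahn--Banach theorem provides $f\in L^s$ such that $\varphi=\G_pf$ satisfies
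$$\int\varphi\,d\mu>\sup_{\sigma\in\mathcal S}\int\varphi\,d\sigma=\int\varphi_+\,d\nu.$$
For the last equality, approximate each $\nu_j$ from below by measures of finite energy, and restrict these to $\{\varphi>0\}$. The function $\varphi$ is quasicontinuous with respect to $\Cp$ \cite[Proposition 6.1.2]{AH}. So the sets $\{\varphi>t\}$ are quasi-open, and (ii) gives $\int\varphi_+d\mu\le\int\varphi_+d\nu$. This contradiction proves the claim.

Choose $\sigma_i\in\mathcal S$ with $\G_p\sigma_i\to\G_p\mu$ in $L^{s'}$. By Theorem \ref{T2}, $u_{\sigma_i}\le u$. By Lemma \ref{limit2} and uniqueness, a subsequence of $\{u_{\sigma_i}\}$ converges to $u_\mu$. Thus $u_\mu\le u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\nu_j\uparrow\nu$ and $\nu_j'\uparrow\nu'$, where $\nu_j,\nu_j'\in\MM(K)$. Applying Proposition \ref{order} to each $\mu=\nu_i$, we see that $\lim u_{\nu_j}\le\lim u_{\nu_j'}$ if and only if $\nu(O)\le\nu'(O)$ for all quasi-open $O$. For $\nu=\nu'$, this shows that $u_\nu$ is well defined. In general it gives the equivalence of (i) and (ii). Formula \eqref{recover} also follows from Proposition \ref{order}.

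Finally, let $u\in\UU(K)$. By Theorem \ref{T1}, $u$ is the limit of a nondecreasing sequence of moderate solutions. By Theorem \ref{T2}, their traces belong to $\MM(K)$ and increase to some $\nu\in\NN(K)$. Hence $u=u_\nu$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C1} and \ref{C2}]
The set of fine traces, its order, and its addition depend only on $K,n,p$, and $q$. This proves the first and last assertions of Corollary \ref{C1}. By Lindel\"of's theorem, the supremum of the continuous functions $u_\mu$, $\mu\in\MM(K)$, equals the supremum of countably many of them, say $u_{\mu_j}$. By Theorem \ref{T1}, the solution $u_\nu$ with $\nu=\sum_j\mu_j$ is the largest element of $\UU(K)$.

If $q<\frac{n(p-1)}{n-p}$, then $ps>n$, and the capacity of every nonempty set is bounded below by a positive constant. So $\MM(K)$ contains all finite measures on $K$, and the quasi-open sets are the open sets. Given $\nu\in\NN(K)$, let $\Sigma$ be the set of points all of whose neighborhoods have infinite measure, and let $\mu=\nu|_{K\setminus\Sigma}$. Then $\Sigma$ is closed and $\mu$ is a Radon measure on $K\setminus\Sigma$. This pair determines the values of $\nu$ on open sets, and is determined by them. Every pair occurs: add to $\mu$ infinite masses at a countable dense subset of $\Sigma$.
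\end{proof}

\begin{thebibliography}{DMOP}

\bibitem[AH]{AH} D. R. Adams and L. I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, Berlin, 1996.

\bibitem[BP]{BP} P. Baras and M. Pierre, \emph{Singularit\'es \'eliminables pour des \'equations semi-lin\'eaires}, Ann. Inst. Fourier \textbf{34} (1984), 185--206.

\bibitem[BBG]{BBG} P. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre, and J. L. V\'azquez, \emph{An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations}, Ann. Scuola Norm. Sup. Pisa \textbf{22} (1995), 241--273.

\bibitem[BV]{BV} M.-F. Bidaut-V\'eron, \emph{Removable singularities and existence for a quasilinear equation with absorption or source term and measure data}, Adv. Nonlinear Stud. \textbf{3} (2003), 25--63.

\bibitem[BNV]{BNV} M.-F. Bidaut-V\'eron, Q.-H. Nguyen, and L. V\'eron, \emph{Quasilinear Lane--Emden equations with absorption and measure data}, J. Math. Pures Appl. \textbf{102} (2014), 315--337.

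\bibitem[BC]{BC} H. Brezis and X. Cabr\'e, \emph{Some simple nonlinear PDE's without solutions}, Boll. Unione Mat. Ital. \textbf{1-B} (1998), 223--262.

\bibitem[DM]{DM} G. Dal Maso and U. Mosco, \emph{Wiener's criterion and $\Gamma$-convergence}, Appl. Math. Optim. \textbf{15} (1987), 15--63.

\bibitem[DMOP]{DMOP} G. Dal Maso, F. Murat, L. Orsina, and A. Prignet, \emph{Renormalized solutions of elliptic equations with general measure data}, Ann. Scuola Norm. Sup. Pisa \textbf{28} (1999), 741--808.

\bibitem[DS]{DS} J. I. D\'\i az and J. E. Sa\'a, \emph{Existence et unicit\'e de solutions positives pour certaines \'equations elliptiques quasilin\'eaires}, C. R. Acad. Sci. Paris \textbf{305} (1987), 521--524.

\bibitem[DHM]{DHM} G. Dolzmann, N. Hungerb\"uhler, and S. M\"uller, \emph{Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side}, J. Reine Angew. Math. \textbf{520} (2000), 1--35.

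\bibitem[D]{D} E. B. Dynkin, \emph{Superdiffusions and Positive Solutions of Nonlinear Partial Differential Equations}, Amer. Math. Soc., Providence, 2004.

\bibitem[DK]{DK} E. B. Dynkin and S. E. Kuznetsov, \emph{Fine topology and fine trace on the boundary associated with a class of semilinear differential equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 897--936.

\bibitem[FP]{FP} D. Feyel and A. de la Pradelle, \emph{Topologies fines et compactifications associ\'ees \`a certains espaces de Dirichlet}, Ann. Inst. Fourier \textbf{27} (1977), 121--146.

\bibitem[FV]{FV} A. Friedman and L. V\'eron, \emph{Singular solutions of some quasilinear elliptic equations}, Arch. Rational Mech. Anal. \textbf{96} (1986), 359--387.

\bibitem[HW]{HW} L. I. Hedberg and T. H. Wolff, \emph{Thin sets in nonlinear potential theory}, Ann. Inst. Fourier \textbf{33} (1983), 161--187.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford Univ. Press, 1993.

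\bibitem[KM]{KM} T. Kilpel\"ainen and J. Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. \textbf{172} (1994), 137--161.

\bibitem[Ma]{Ma} M. Marcus, \emph{Complete classification of the positive solutions of $-\Delta u+u^q=0$}, J. Anal. Math. \textbf{117} (2012), 187--220.

\bibitem[MV1]{MV1} M. Marcus and L. V\'eron, \emph{The precise boundary trace of positive solutions of the equation $\Delta u=u^q$ in the supercritical case}, Contemp. Math. \textbf{446} (2007), 345--383.

\bibitem[MV2]{MV2} M. Marcus and L. V\'eron, \emph{Maximal solutions for $-\Delta u+u^q=0$ in open and finely open sets}, arXiv:0810.1667.

\bibitem[Ms]{Ms} B. Mselati, \emph{Classification and probabilistic representation of the positive solutions of a semilinear elliptic equation}, Mem. Amer. Math. Soc. \textbf{168} (2004), no. 798.

\bibitem[NV]{NV} Q.-H. Nguyen and L. V\'eron, \emph{Wiener criteria for existence of large solutions of quasilinear elliptic equations with absorption}, arXiv:1308.2956.

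\bibitem[PV]{PV} N. C. Phuc and I. E. Verbitsky, \emph{Quasilinear and Hessian equations of Lane--Emden type}, Ann. of Math. \textbf{168} (2008), 859--914. Numbering refers to the January 2005 version, arXiv:math/0501483.

\bibitem[SV]{SV} N. Saintier and L. V\'eron, \emph{Nonlinear elliptic equations with measure valued absorption potential}, arXiv:1803.03150.

\bibitem[Tr]{Tr} N. S. Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. \textbf{20} (1967), 721--747.

\bibitem[VV]{VV} J. L. V\'azquez and L. V\'eron, \emph{Removable singularities of some strongly nonlinear elliptic equations}, Manuscripta Math. \textbf{33} (1980), 129--144.

\end{thebibliography}

\end{document}
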